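\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{times}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}{Problem}
\newtheorem{mainthm}{Theorem}

\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\res}{\upharpoonright}
\newcommand{\cat}{{}^\frown}
\newcommand{\CH}{\textsf{CH}}
\newcommand{\CAT}{\textsf{CAT}}
\newcommand{\ORT}{\textsf{ORT}}
\newcommand{\ZFC}{\textsf{ZFC}}
\newcommand{\MA}{\textsf{MA}_{\omega_1}}

\begin{document}

\title{Shelah's Conjecture and the Continuum Hypothesis}
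\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Continuum Hypothesis (\CH) is consistent with the statement that any two Aronszajn lines have, up to reversal, a common uncountable suborder. In our model every Aronszajn line has a Countryman suborder and the coloring axiom for trees holds. This solves four problems of Krueger and Martinez Mendoza, who obtained the corresponding result for Countryman lines. No large cardinals are used. The same forcing shows that a five element basis for the uncountable linear orders is consistent relative to \ZFC\ alone and follows from the Bounded Proper Forcing Axiom.
\end{abstract}

\maketitle

\section{Introduction}

An uncountable linear order is an \emph{Aronszajn line} if it embeds neither $\omega_1$, nor the converse order $\omega_1^*$, nor any uncountable set of reals. Among these lines are the \emph{Countryman lines}, the uncountable linear orders $C$ for which countably many chains cover the product order $C^2$. Shelah \cite{Sh76} constructed the first Countryman line. Following \cite{KM}, call two linear orders \emph{compatible} if some uncountable suborder of the first embeds into the second or into its converse. The basis problem for Aronszajn lines centers on three statements:
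\begin{enumerate}
\item[(A)] (Shelah's conjecture) Each Aronszajn line has a Countryman suborder.
\item[(B)] The Countryman lines are pairwise compatible.
\item[(C)] The Aronszajn lines are pairwise compatible.
\end{enumerate}
Statement (C) is equivalent to the conjunction of (A) and (B). A close relative of (A) is the \emph{coloring axiom for trees} (\CAT) of Abraham and Shelah \cite{AS}. It says that whenever the nodes of a rooted Aronszajn tree are given two colors, there is an uncountable antichain whose pairwise meets all have the same color.

Moore \cite{Mo06} derived \CAT\ and (A) from the Proper Forcing Axiom, and thereby obtained a five element basis for the uncountable linear orders. His argument relies on a reflection principle with large cardinal strength. K\"onig, Larson, Moore, and Veli\v{c}kovi\'c \cite{KLMV} reduced the assumption needed for consistency to a large cardinal hypothesis weaker than a Mahlo cardinal, which is the best earlier bound known to us. Martin's axiom does not suffice even for (B), as was shown recently by Moore and Todor\v{c}evi\'c \cite{MT} and by Polymeris \cite{Po}.

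Under \CH\ the Aronszajn lines have no two element basis (\cite[Cor.\ 4.11(a)]{Ba82}). Nevertheless, Krueger and Martinez Mendoza \cite{KM} proved that \CH\ is consistent with (B). They also proved that \CH\ is consistent with a fragment of \CAT, namely that Todor\v{c}evi\'c's filter $\Ucal(T)$ is an ultrafilter for every coherent Aronszajn tree $T$. Their Problems 1--4 ask whether \CH\ is consistent with (C), with \CAT\ for a single tree, with \CAT, and with (A). We answer all four positively.

\begin{mainthm} \label{main CH}
If \ZFC\ is consistent, then so is $\ZFC + \CH$ together with all of the following:
\begin{enumerate}
\item Given two Aronszajn lines, there is a Countryman line $C$ such that each of the two embeds $C$ or $C^*$. In particular, (A), (B), and (C) hold.
\item \CAT.
\item $\Ucal(T)$ is an ultrafilter for every coherent Aronszajn tree $T$.
\end{enumerate}
\end{mainthm}

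The proof does not use Moore's theorem, and it removes the large cardinals from the consistency of the five element basis.

\begin{mainthm} \label{main basis}
The existence of a five element basis for the uncountable linear orders follows from the Bounded Proper Forcing Axiom, and it is consistent relative to \ZFC.
\end{mainthm}

Both theorems come from one Ramsey principle. An \emph{open graph} on an $\omega_1$-tree $T$ is a symmetric relation $H$, holding only between incomparable nodes, such that $x \mathrel{H} y$, $x \le_T x'$, and $y \le_T y'$ imply $x' \mathrel{H} y'$. A \emph{clique} is a set of pairwise related nodes. The graph is \emph{rich} if for all $0 < n < \omega$, every uncountable downwards closed subset of the level product $T^{\otimes n}$ contains tuples $\vec x$ and $\vec y$ of equal height with $x_i \mathrel{H} y_i$ for all $i < n$. The \emph{open Ramsey principle for trees} is the statement:
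\begin{enumerate}
\item[(\ORT)] If the union of finitely many open graphs on an $\omega_1$-tree is rich, then one of the graphs has an uncountable clique.
\end{enumerate}

\begin{mainthm} \label{main forcing}
Suppose that the union of finitely many open graphs on an $\omega_1$-tree is rich. Then some proper forcing of size at most $2^{\omega_1}$ adds an uncountable clique for one of the graphs and adds no reals.
\end{mainthm}

Our poset uses Shelah's method of promises \cite[Ch.\ V, Sec.\ 6]{Sh98}, in a form close to that of \cite{KM}. The difficulty is to decide which promises to allow and which branches to follow when building a master condition. Our notions of null and positive descend from rejection and acceptance in \cite{Mo06} and from their reformulation through subtrees in \cite{KLMV}. There are two new ingredients. A maximal family of relations, supplied by Zorn's lemma, takes over the role of Martin's axiom. An amalgamation property (Proposition \ref{amalgamation}), valid over every suitable countable model, makes reflection unnecessary.

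The iteration also differs from that of \cite{KM}. Moore \cite{Mo08} showed that a weak form of club guessing refutes (A), and $\omega$-proper forcing preserves club guessing sequences. So over a ground model such as $L$, no $(<\!\omega_1)$-proper iteration can prove Theorem \ref{main CH}. We show that our posets are \emph{weakly} $(<\!\omega_1)$-proper and apply an iteration theorem of Eisworth and Nyikos \cite{EN}.

The article is organized as follows. Section \ref{background} fixes notation. Section \ref{strategy} derives the consequences of \ORT\ and states the iteration theorems we quote. Theorem \ref{main forcing} is proved in Sections \ref{large}--\ref{total}, and Theorems \ref{main CH} and \ref{main basis} in Sections \ref{weak} and \ref{iteration}. Section \ref{further} contains one more consequence and some questions.

\section{Background on Trees and Linear Orders} \label{background}

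An \emph{$\omega_1$-tree} has height $\omega_1$ and countable levels. All of our trees are Hausdorff, so a node of limit height is determined by its predecessors. We write $W_\alpha$ for level $\alpha$ of $W$, $W \res \alpha$ for the union of the earlier levels, $w \res \alpha$ for the node of height $\alpha$ at or below $w$, and $W[w]$ for the set of nodes comparable with $w$. The products $V \otimes W$ and $W^{\otimes n}$ consist of tuples of nodes of a common height, ordered coordinatewise. Tuples are non-empty, and we identify $W^{\otimes 1}$ with $W$. Two tuples are \emph{disjoint} if they have no entry in common.

A \emph{subtree} is an uncountable downwards closed subset. An $\omega_1$-tree is \emph{pruned} if each node has extensions on all higher levels. Every $\omega_1$-tree has a pruned subtree. A \emph{morphism} is a map between $\omega_1$-trees which preserves height and order. The range of a morphism is a subtree, and so is the preimage of any subtree of the range.

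Throughout, $\lambda$ is a sufficiently large regular cardinal. For a countable $N \prec H(\lambda)$, let $\delta_N = N \cap \omega_1$. If $W \in N$ is an $\omega_1$-tree, then $W \cap N = W \res \delta_N$. An \emph{$N$-branch} of $W$ is a chain $b \subseteq W \res \delta_N$ which meets every level below $\delta_N$, and $b \res \gamma$ denotes its node of height $\gamma$. We do not require $b$ to have an upper bound in $W$. Each node of height at least $\delta_N$ determines an $N$-branch, and we identify the nodes of height $\delta_N$ with their $N$-branches. Morphisms in $N$ send $N$-branches to $N$-branches, and an $N$-branch of $W^{\otimes n}$ amounts to an $n$-tuple of $N$-branches of $W$.

\begin{lemma} \label{overspill}
Let $W \in N$ be an $\omega_1$-tree. If $Z \in N$ is a downwards closed subset of $W$ which contains an $N$-branch, then $Z$ is a subtree.
\end{lemma}

\begin{proof}
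If $Z$ were countable, its heights would be bounded by an ordinal in $N \cap \omega_1$.
\end{proof}

The next lemma is a weak form of a well-known fact from \cite{BMR}.

\begin{lemma} \label{splitting}
Every subtree $Y$ of a product $T^0 \otimes \cdots \otimes T^{n-1}$ of Aronszajn trees contains two tuples of equal height which differ in every coordinate.
\end{lemma}

\begin{proof}
We may assume that $Y$ is pruned. Suppose that $k < n$ and that $\vec x, \vec y \in Y$ have equal height and differ in each coordinate below $k$. The projection of $Y[\vec x]$ to $T^k$ is uncountable, so it is not a chain. Hence $\vec x$ has two extensions in $Y$ of equal height which differ in coordinate $k$. Extend $\vec y$ within $Y$ to that height. The result differs from one of those two tuples in every coordinate up to and including $k$. The lemma follows by induction.
\end{proof}

Every Aronszajn line $L$ has a \emph{partition tree}. This is an Aronszajn tree whose nodes are non-empty convex subsets of $L$, ordered by reverse inclusion, in which incomparable nodes are disjoint (see \cite[Th.\ 4.2]{Ba82} or \cite[Sec.\ 3]{KM}). Of two incomparable nodes, one lies entirely to the left of the other.

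A downwards closed tree $T \subseteq {}^{<\omega_1}\omega$ is \emph{coherent} if any two nodes of equal height differ in finitely many places. A set $X \subseteq \omega_1$ belongs to $\Ucal(T)$ if some uncountable antichain of $T$ has all of its pairwise meets on levels in $X$. If $T$ is a coherent Aronszajn tree with no Suslin subtree, then $\Ucal(T)$ is a filter (\cite[Ch.\ 4]{To07}).

\section{Compatibility of Aronszajn Lines} \label{strategy}

We first reduce Theorem \ref{main CH} to the consistency of $\CH + \ORT$.

\begin{lemma} \label{consequences}
\ORT\ implies statements (1)--(3) of Theorem \ref{main CH}.
\end{lemma}

\begin{proof}
(1) Let $L$ and $J$ be Aronszajn lines with partition trees $T$ and $S$. Consider nodes $(x,y)$ and $(x',y')$ of $T \otimes S$ such that $x$ is incomparable with $x'$ and $y$ is incomparable with $y'$. Join them in $H_0$ if the statements $x <_L x'$ and $y <_J y'$ have the same truth value, and in $H_1$ otherwise. These are open graphs, and their union is rich by Lemma \ref{splitting}. Let $\{ (x_\xi,y_\xi) : \xi < \omega_1 \}$ be an injectively listed clique for one of them, and choose points $a_\xi \in x_\xi$ and $b_\xi \in y_\xi$. The map $a_\xi \mapsto b_\xi$ is strictly increasing or strictly decreasing. This proves (C).

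The class of Countryman lines is non-empty and closed under converses and uncountable suborders. So (C) gives a Countryman line $C_0 \subseteq L$. Applying (C) to $C_0$ and $J$ gives an uncountable $C \subseteq C_0$ such that $J$ embeds $C$ or $C^*$.

(2) Given a coloring of a rooted Aronszajn tree with colors $0$ and $1$, join two incomparable nodes in $H_i$ if their meet has color $i$. These graphs are open, and their union is rich by Lemma \ref{splitting}. An uncountable clique is an antichain as required.

(3) By (2) there are no Suslin trees, so $\Ucal(T)$ is a filter. Given $X \subseteq \omega_1$, color each node according to whether its height is in $X$. By (2), either $X$ or its complement is in $\Ucal(T)$.
\end{proof}

We will force \ORT\ by a countable support iteration of length $\omega_2$. The rest of this section records what we need about such iterations.

Let $\Q \in N$ be a forcing, where $N \prec H(\lambda)$ is countable. A \emph{generic sequence for $N$} is a descending $\omega$-sequence in $\Q \cap N$ which meets every dense open subset of $\Q$ in $N$. A \emph{total master condition for $N$} is a condition which extends some member of $D \cap N$ for every such set $D$. The forcing is \emph{totally proper} if for all such $N$, every condition in $N$ extends to a total master condition for $N$. Equivalently, $\Q$ is proper and adds no reals.

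\begin{defn}
A \emph{tower} is a continuous increasing sequence $\langle N_i : i \le \alpha \rangle$ of countable elementary substructures of $H(\lambda)$, where $\alpha < \omega_1$, such that $\langle N_j : j \le i \rangle \in N_{i+1}$ for all $i < \alpha$. A totally proper forcing $\Q$ is \emph{weakly $(<\!\omega_1)$-proper} if for every tower with $\Q \in N_0$ and every $p \in \Q \cap N_0$, there is $q \le p$ for which
$$
\{ i \le \alpha : q \text{ is a total master condition for } N_i \}
$$
has order type $\alpha+1$.
\end{defn}

\begin{defn} \label{iteration condition}
Let $\R$ be a totally proper forcing and let $\dot \Q$ be an $\R$-name for a forcing. Consider any objects satisfying:
\begin{enumerate}
\item $N_0 \in N_1$ are countable elementary substructures of $H(\lambda)$ and $\R, \dot \Q \in N_0$;
\item $\bar G \in N_1$ is an $N_0$-generic filter on $\R \cap N_0$;
\item $G_0,\ldots,G_{k-1}$ are finitely many $N_1$-generic filters on $\R \cap N_1$, each containing $\bar G$;
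\item $\dot q \in N_0$ is a name for a member of $\dot \Q$.
\end{enumerate}
The name $\dot \Q$ satisfies the \emph{iteration condition for $\R$} if there is always a sequence $\langle \dot q_n : n < \omega \rangle \in N_1$ of names from $N_0$, with $\dot q_0 = \dot q$, such that each $G_l$ has a member forcing that this is a generic sequence for $N_0[\dot G]$ with a lower bound in $\dot \Q$.
\end{defn}

\begin{thm}[Eisworth and Nyikos {\cite[Th.\ 4]{EN}}; see also \cite{DE}] \label{EN theorem}
Let $\langle \R_\xi, \dot \Q_\xi : \xi < \epsilon \rangle$ be a countable support iteration. Assume that for all $\xi < \epsilon$:
\begin{enumerate}
\item $\R_\xi$ forces that $\dot \Q_\xi$ is totally proper and weakly $(<\!\omega_1)$-proper;
\item if $\R_\xi$ is totally proper, then $\dot \Q_\xi$ satisfies the iteration condition for $\R_\xi$.
\end{enumerate}
Then the limit $\R_\epsilon$ is totally proper.
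\end{thm}

To preserve $\omega_2$ we use the \emph{$\omega_2$-p.i.c.}\ (\cite[Ch.\ VIII, Def.\ 2.1]{Sh98}). Fix a well-ordering $\lhd$ of $H(\lambda)$. The following statement implies that $\Q$ has the $\omega_2$-p.i.c., whose definition demands the conclusion only for certain $N$, $N'$, and $h$.
\begin{enumerate}
\item[$(*)$] Suppose that $N, N' \prec (H(\lambda),\in,\lhd)$ are countable and contain $\Q$, that $h : N \to N'$ is an isomorphism fixing $N \cap N'$ pointwise, and that $p \in \Q \cap N$. Then some $q \le p, h(p)$ is generic for both models and forces that $r \in \dot G$ iff $h(r) \in \dot G$ for all $r \in \Q \cap N$.
\end{enumerate}

\begin{thm}[Shelah {\cite[Ch.\ VIII, Sec.\ 2]{Sh98}}] \label{pic theorem}
Every proper forcing of size at most $\omega_1$ has the $\omega_2$-p.i.c. Under \CH, a countable support iteration of length $\omega_2$ of proper forcings with the $\omega_2$-p.i.c.\ is $\omega_2$-c.c., and each of its initial segments of length less than $\omega_2$ preserves \CH.
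\end{thm}

From now through Section \ref{weak}, fix an $\omega_1$-tree $T$ and open graphs $H_0,\ldots,H_{r-1}$ on $T$ whose union $H_*$ is rich.

\section{Large Relations} \label{large}

By a \emph{relation on} an $\omega_1$-tree $W$ we now mean a subset of $W^{\otimes 2}$. For a morphism $\pi$ with domain $W$ and a set of pairs $E$, let
$$
\pi^* E = \{ (v,w) \in W^{\otimes 2} : (\pi(v),\pi(w)) \in E \}.
$$

\begin{defn}
Let $\Ccal$ be a set of pairs $(Z,E)$, where $Z$ is a subtree of some $T^{\otimes n}$ and $E$ is a relation on $Z$.
\begin{enumerate}
\item A relation on an $\omega_1$-tree $W$ is \emph{$\Ccal$-large} if it contains the intersection of finitely many relations of the form $\pi^* E$, where $(Z,E) \in \Ccal$ and $\pi : W \to Z$ is a morphism. One member of $\Ccal$ may be used with several morphisms, and the empty intersection is $W^{\otimes 2}$.
\item $\Ccal$ is \emph{centered} if on every $\omega_1$-tree, every $\Ccal$-large relation is non-empty.
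\end{enumerate}
\end{defn}

The family whose only member is $(T, H_* \cap T^{\otimes 2})$ is centered. To see this, given morphisms $\pi_0,\ldots,\pi_{n-1} : W \to T$, apply richness to the range of $w \mapsto (\pi_0(w),\ldots,\pi_{n-1}(w))$. Being centered is a property of finite character. So by Zorn's lemma we can fix a maximal centered family $\Ccal$ containing $(T, H_* \cap T^{\otimes 2})$.

We say \emph{large} for $\Ccal$-large. Two facts are immediate from the definition and will be used repeatedly:
\begin{itemize}
\item The large relations on any $\omega_1$-tree form a proper filter.
\item If $\pi : V \to W$ is a morphism and $E$ is large on $W$, then $\pi^* E$ is large on $V$. In particular, large relations restrict to large relations on subtrees.
\end{itemize}

\begin{defn}
For an open graph $H$ on $T$, let $H^n$ be the relation on $T^{\otimes n}$ which holds of $(\vec x,\vec y)$ when $x_i \mathrel{H} y_i$ for all $i < n$. A subtree $Z \subseteq T^{\otimes n}$ is \emph{$H$-null} if $(Z, Z^{\otimes 2} \setminus H^n) \in \Ccal$. Otherwise it is \emph{$H$-positive}.
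\end{defn}

\begin{lemma} \label{color}
$T$ is $H_i$-positive for some $i < r$.
\end{lemma}

\begin{proof}
Otherwise $H_* \cap T^{\otimes 2}$ and the relations $T^{\otimes 2} \setminus H_i$ for $i < r$ are all large on $T$. But their intersection is empty.
\end{proof}

Fix such an $i$ and let $H = H_i$. The words \emph{null}, \emph{positive}, and \emph{clique} refer to $H$ from now on.

\begin{defn}
A \emph{witness} for a subtree $Z \subseteq T^{\otimes n}$ is a sequence $(W,\pi_0,\ldots,\pi_{m-1})$ such that $W$ is an $\omega_1$-tree, each $\pi_j : W \to Z$ is a morphism, and $\bigcup_{j<m} \pi_j^* H^n$ is large on $W$.
\end{defn}

Note that $m > 0$ in any witness. The next lemma is our only use of maximality.

\begin{lemma} \label{witness}
A subtree $Z \subseteq T^{\otimes n}$ is positive iff it has a witness. Consequently:
\begin{enumerate}
\item every subtree of a null tree is null;
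\item every positive subtree of $T^{\otimes n}$ contains two tuples related by $H^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E = Z^{\otimes 2} \setminus H^n$. If $Z$ is null, then for any morphisms $\pi_j : W \to Z$ with $j < m$, the relation $\bigcap_j \pi_j^* E$ is large. So its complement $\bigcup_j \pi_j^* H^n$ is not large.

If $Z$ is positive, then $\Ccal \cup \{ (Z,E) \}$ is not centered. So there are an $\omega_1$-tree $W$, a large relation $F$ on $W$, and finitely many morphisms $\pi_j : W \to Z$ such that $F \cap \bigcap_j \pi_j^* E = \emptyset$. Then $F \subseteq \bigcup_j \pi_j^* H^n$, and we have a witness.

Statement (1) holds because a witness for a subtree of $Z$ is a witness for $Z$. Statement (2) holds because large relations are non-empty.
\end{proof}

\section{Promises}

\begin{defn}[Promises]
A \emph{promise} is a pruned subtree of some $T^{\otimes n}$ all of whose subtrees are positive.
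\end{defn}

\begin{lemma}[Existence of Promises] \label{existence}
Every positive tree contains a promise.
\end{lemma}

\begin{proof}
Let $Z \subseteq T^{\otimes n}$ be positive, with witness $(W,\pi_0,\ldots,\pi_{m-1})$. It is enough to find a subtree of $Z$ with no null subtree, since we can then prune it. Suppose instead that every subtree of $Z$ has a null subtree.

Define subtrees $W = W^0 \supseteq \cdots \supseteq W^m$ as follows. Given $W^j$, choose a null subtree $R_j$ of $\pi_j[W^j]$ and let $W^{j+1} = W^j \cap \pi_j^{-1}[R_j]$. Each $\pi_j$ maps $W^m$ into $R_j$, so the complement of $\pi_j^* H^n$ is large on $W^m$. But the restriction of $\bigcup_j \pi_j^* H^n$ to $W^m$ is also large. These $m+1$ large relations have empty intersection, which is impossible.
\end{proof}

\begin{lemma} \label{promise splitting}
Let $P \subseteq T^{\otimes n}$ be a promise and let $\vec x \in P$. Then some level of $P$ contains infinitely many tuples above $\vec x$ which are pairwise related by $H^n$.
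\end{lemma}

\begin{proof}
Let $\vec x_0 = \vec x$. Given $\vec x_k \in P$, the subtree $P[\vec x_k]$ is positive, so it contains tuples $\vec y_k$ and $\vec x_{k+1}$ related by $H^n$. Being incomparable, both lie strictly above $\vec x_k$. Now extend all of the tuples $\vec y_k$ within $P$ to a common level. If $k < l$, then $\vec y_l$ lies above $\vec x_{k+1}$. So the extensions are pairwise related by $H^n$, because $H$ is open.
\end{proof}

\section{Tuples}

Call a countable $N \prec H(\lambda)$ \emph{suitable} if $T$, $H$, and $\Ccal$ belong to $N$. A master condition for $N$ will be built by following longer and longer tuples of $N$-branches. This section describes the tuples which are safe to follow.

\begin{defn}
Let $N$ be suitable. An $N$-branch of $T^{\otimes n}$ is \emph{positive over $N$} if it is not contained in any null subtree of $T^{\otimes n}$ which belongs to $N$. A tuple of height at least $\delta_N$ is \emph{positive over $N$} if the $N$-branch below it is.
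\end{defn}

\begin{lemma} \label{promise positive}
If $N$ is suitable and $P \in N$ is a promise, then every $N$-branch of $P$ is positive over $N$.
\end{lemma}

\begin{proof}
Suppose that such a branch is contained in a null tree $R \in N$. By Lemmas \ref{overspill} and \ref{witness}(1), $P \cap R$ is a null subtree of $P$, contrary to the definition of a promise.
\end{proof}

The concatenation of two tuples which are positive over $N$ need not be positive over $N$. However, a witness supplies finitely many candidates for the second tuple, and one of them always works.

\begin{prop}[Amalgamation] \label{amalgamation}
Assume the following:
\begin{enumerate}
\item $N$ is suitable;
\item $\vec b$ is an $N$-branch of $T^{\otimes l}$ which is positive over $N$;
\item $(W,\pi_0,\ldots,\pi_{m-1}) \in N$ is a witness for a subtree of $T^{\otimes n}$;
\item $w$ is an $N$-branch of $W$.
\end{enumerate}
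Then $\vec b \cat \pi_j(w)$ is positive over $N$ for some $j < m$.
\end{prop}

\begin{proof}
Suppose not. For each $j < m$, fix a null tree $R_j \subseteq T^{\otimes (l+n)}$ in $N$ which contains $\vec b \cat \pi_j(w)$. Define
$$
X = \{ (\vec x,v) \in T^{\otimes l} \otimes W : \vec x \cat \pi_j(v) \in R_j \text{ for all } j < m \},
$$
and let $Z$ be the projection of $X$ to $T^{\otimes l}$. Both sets are downwards closed and belong to $N$. For all $\gamma < \delta_N$ we have $(\vec b \res \gamma, w \res \gamma) \in X$. So $Z$ contains $\vec b$, and it is a subtree by Lemma \ref{overspill}. By (2), $Z$ is positive. Fix a witness $(V,\sigma_0,\ldots,\sigma_{k-1})$ for $Z$, and let
$$
Y = \{ (u,v_0,\ldots,v_{k-1}) \in V \otimes W^{\otimes k} : (\sigma_i(u),v_i) \in X \text{ for all } i < k \}.
$$
This set is downwards closed. Since each $\sigma_i$ maps into $Z$, every $u \in V$ is the first coordinate of a member of $Y$. Thus $Y$ is an $\omega_1$-tree.

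Consider the following requirements on members $(u,v_0,\ldots,v_{k-1})$ and $(u',v_0',\ldots,v_{k-1}')$ of $Y$ of equal height:
\begin{enumerate}
\item[(a)] for some $i < k$, $H^l$ relates $\sigma_i(u)$ and $\sigma_i(u')$;
\item[(b)] for each $i < k$ there is $j < m$ such that $H^n$ relates $\pi_j(v_i)$ and $\pi_j(v_i')$;
\item[(c)] for all $i < k$ and $j < m$, $H^{l+n}$ does not relate $\sigma_i(u) \cat \pi_j(v_i)$ and $\sigma_i(u') \cat \pi_j(v_i')$.
\end{enumerate}
Each defines a large relation on $Y$. Indeed, (a) is the pullback of a large relation on $V$, and (b) is the intersection of $k$ pullbacks of a large relation on $W$. For (c), note that the map sending $(u,v_0,\ldots,v_{k-1})$ to $\sigma_i(u) \cat \pi_j(v_i)$ is a morphism from $Y$ into the null tree $R_j$.

Hence some pair satisfies all three requirements. Choose $i$ as in (a), and then choose $j$ for this $i$ as in (b). These indices violate (c).
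\end{proof}

\section{The Poset}

\begin{defn}
A set $A \subseteq T_\alpha$ \emph{fulfills} a promise $P$ if $P_\alpha$ contains infinitely many pairwise disjoint injective tuples with all entries in $A$.
\end{defn}

\begin{defn}
The forcing $\p = \p(T,H,\Ccal)$ consists of all $p = (\alpha_p,A_p,B_p,\Gamma_p)$ such that:
\begin{enumerate}
\item $\alpha_p < \omega_1$, $A_p \subseteq T_{\alpha_p}$, and $B_p \subseteq T \res \alpha_p$;
\item $A_p \cup B_p$ is a clique;
\item $\Gamma_p$ is a non-empty countable set of promises, each fulfilled by $A_p$.
\end{enumerate}
Let $q \le p$ if $\alpha_p \le \alpha_q$, $B_p \subseteq B_q$, $\Gamma_p \subseteq \Gamma_q$, and $x \res \alpha_p \in A_p$ for all $x \in A_q$.
\end{defn}

The set $B_p$ approximates the generic clique, and $A_p$ keeps room for it to grow. Clearly $|\p| \le 2^{\omega_1}$. The poset is non-empty: by Lemmas \ref{existence} and \ref{promise splitting} there are a promise $P \subseteq T$ and an infinite clique $A$ in some level $P_\alpha$, and then $(\alpha,A,\emptyset,\{P\})$ is a condition. When a largest element is needed, we force below a fixed condition.

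Every suitable model contains $\p$. Conversely, all that we use about $(T,H,\Ccal)$ is that $H$ is open, $\Ccal$ is maximal centered, and $T$ is positive. By elementarity, a model containing $\p$ contains some such triple which defines $\p$. So in verifying properness and its variants it is enough to consider suitable models.

\begin{defn}
Let $\vec b$ be a tuple of nodes of a common height at least $\alpha_p$, or a tuple of $N$-branches where $\alpha_p < \delta_N$. We say that $p$ \emph{carries} $\vec b$ if $\vec b \res \alpha_p$ is injective and has all entries in $A_p$.
\end{defn}

\begin{lemma} \label{starting tuple}
Let $p \in \p$ and $\alpha_p \le \beta < \omega_1$. Then $p$ carries a tuple of height $\beta$ which is positive over every suitable $N$ with $p \in N$ and $\delta_N \le \beta$.
\end{lemma}

\begin{proof}
Choose $P \in \Gamma_p$ and a member of $P_{\alpha_p}$ carried by $p$, and extend it to a member of $P_\beta$. If $p \in N$ then $P \in N$, so Lemma \ref{promise positive} applies.
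\end{proof}

\begin{lemma}[Extension] \label{extension}
Assume the following:
\begin{enumerate}
\item $p \in \p$ and $\alpha_p < \beta < \omega_1$;
\item $F \subseteq A_p$ is finite;
\item $A \subseteq T_\beta$ is a clique, possibly empty, and $x \res \alpha_p \in F$ for all $x \in A$.
\end{enumerate}
Then there is $q \le p$ such that $\alpha_q = \beta$, $B_q = B_p$, and $\{ x \in A_q : x \res \alpha_p \in F \} = A$.
\end{lemma}

\begin{proof}
List $\Gamma_p$ as $\langle P^k : k < \omega \rangle$, repeating each promise infinitely often. Recursively choose $\vec x_k \in P^k$ of height $\alpha_p$, carried by $p$, which avoids $F$ and is disjoint from the earlier choices. This is possible because a finite set meets only finitely many members of a pairwise disjoint family. Extend each $\vec x_k$ within $P^k$ to height $\beta$. Let $A_q$ consist of the members of $A$ and the entries of these extensions. Then $A_q$ fulfills each promise in $\Gamma_p$.

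Two distinct members of $A_q$ either both lie in $A$ or lie above distinct members of $A_p$. In both cases they are related by $H$. By openness, each member of $A_q$ is also related to each member of $B_p$. So $q = (\beta,A_q,B_p,\Gamma_p)$ is as required.
\end{proof}

\begin{lemma} \label{generic clique}
For each $\gamma < \omega_1$, the conditions $q$ such that $B_q$ has a member of height greater than $\gamma$ are dense.
\end{lemma}

\begin{proof}
Let $p \in \p$. By Lemma \ref{extension} we may assume that $\alpha_p > \gamma$. Since $\Gamma_p \ne \emptyset$, we can pick $x \in A_p$. Apply Lemma \ref{extension} with $F = \{x\}$ and $A = \emptyset$ to get $q$. Then $x$ is related to every member of $A_q \cup B_q$, so we may add $x$ to $B_q$.
\end{proof}

\begin{lemma}[Adding Promises] \label{adding}
Suppose that $p \in \p$, $P$ is a promise, and $p$ carries some $\vec x \in P_{\alpha_p}$. Then there is $q \le p$ with $P \in \Gamma_q$.
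\end{lemma}

\begin{proof}
Take an infinite family of tuples above $\vec x$ as in Lemma \ref{promise splitting}, and let $A$ be the set of their entries. Entries in the same coordinate of different tuples are related by the choice of the family. Entries in different coordinates are related because they lie above distinct members of $A_p$. So $A$ is a clique which fulfills $P$. Apply Lemma \ref{extension} to $A$, with $F$ the set of entries of $\vec x$, and add $P$ to the promises of the resulting condition.
\end{proof}

Let $\langle p_k : k < \omega \rangle$ be a descending sequence in $\p$ such that $\delta = \sup_k \alpha_{p_k}$ is not attained. A node of $T_\delta$, or a cofinal branch of $T \res \delta$, \emph{survives} the sequence if its restriction to $\alpha_{p_k}$ is in $A_{p_k}$ for all $k$. By the definition of the ordering, it is enough that this hold for all large $k$.

\begin{lemma}[Limits] \label{limits}
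For such a sequence, let $A$ be the set of surviving nodes of $T_\delta$ and let $B = \bigcup_k B_{p_k}$. Suppose that $\Gamma \supseteq \bigcup_k \Gamma_{p_k}$ is a countable set of promises, each fulfilled by $A$. Then $(\delta,A,B,\Gamma)$ is a condition below every $p_k$.
\end{lemma}

\begin{proof}
We only need to check that $A \cup B$ is a clique. Take two distinct members, and replace any which lies in $A$ by its restriction to $\alpha_{p_k}$. As $T$ is Hausdorff, for large $k$ this yields two distinct members of the clique $A_{p_k} \cup B_{p_k}$. Now use openness.
\end{proof}

\section{Total Properness} \label{total}

The first lemma follows Shelah's promise argument (compare \cite[Sec.\ 9]{KM}). Positivity is what guarantees that the tree of counterexamples contains a promise.

\begin{lemma} \label{dense}
Assume the following:
\begin{enumerate}
\item $N$ is suitable and $p \in \p \cap N$;
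\item $D \in N$ is a dense subset of $\p$;
\item $\vec b$ is an $N$-branch of $T^{\otimes n}$ which is positive over $N$ and carried by $p$.
\end{enumerate}
Then some $q \le p$ in $D \cap N$ carries $\vec b$.
\end{lemma}

\begin{proof}
Let $\vec x = \vec b \res \alpha_p$. Let $Z$ be the set of $\vec y \in T^{\otimes n}$ comparable with $\vec x$ which are not carried by any $q \le p$ in $D$ with $\alpha_q$ at most the height of $\vec y$. Then $Z$ is downwards closed and $Z \in N$.

Suppose that the lemma fails. For each $\gamma < \delta_N$, the tuple $\vec b \res \gamma$ is in $N$, so by elementarity it is in $Z$. Thus $Z$ is a subtree in $N$ which contains $\vec b$, and hence $Z$ is positive. By Lemma \ref{existence}, fix a promise $P \subseteq Z$. Its only member of height $\alpha_p$ is $\vec x$. By Lemma \ref{adding} and density, there is $q \le p$ in $D$ with $P \in \Gamma_q$. Then $q$ carries a member of $P_{\alpha_q}$, which contradicts $P \subseteq Z$.
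\end{proof}

For the iteration we need generic sequences which are prepared for several guesses about level $\delta_N$ at once.

\begin{defn}
Let $N$ be suitable.
\begin{enumerate}
\item A \emph{selector} for $N$ is a function $s$ which assigns to each $\omega_1$-tree $W \in N$ an $N$-branch $s(W)$ of $W$. It is \emph{true} if $s(W) \in W_{\delta_N}$ for all $W$.
\item A generic sequence $\langle p_k : k < \omega \rangle$ for $N$ \emph{obeys} $s$ if for every $P \in \bigcup_k \Gamma_{p_k}$, there are infinitely many pairwise disjoint injective tuples of surviving branches, each of the form $\pi(s(W))$ for some morphism $\pi : W \to P$ in $N$.
\end{enumerate}
\end{defn}

True selectors clearly exist. By Lemma \ref{extension}, the heights $\alpha_{p_k}$ along a generic sequence are cofinal in $\delta_N$. If $s$ is true, then the tuples in (2) belong to $P_{\delta_N}$. So Lemma \ref{limits} gives:

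\begin{lemma} \label{true bound}
A generic sequence for $N$ which obeys a true selector has a lower bound $q$ such that $\alpha_q = \delta_N$ and $A_q$ is the set of all surviving nodes of $T_{\delta_N}$.
\end{lemma}

\begin{prop} \label{sequences}
Assume the following:
\begin{enumerate}
\item $N$ is suitable and $p \in \p \cap N$;
\item $\vec b$ is a tuple of $N$-branches which is positive over $N$ and carried by $p$;
\item $\Scal$ is a non-empty countable set of selectors for $N$.
\end{enumerate}
Then there is a generic sequence for $N$ which starts with $p$, consists of conditions carrying $\vec b$, and obeys every member of $\Scal$.
\end{prop}

By Lemma \ref{starting tuple}, a tuple as in (2) exists for every $p \in \p \cap N$.

\begin{proof}
List the dense open subsets of $\p$ in $N$ as $\langle D_k : k < \omega \rangle$. List the pairs consisting of a member of $\Scal$ and a promise in $N$ as $\langle (s_k,P^k) : k < \omega \rangle$, repeating each pair infinitely often. We construct conditions $p_k \in N$ and tuples $\vec b_k$ of $N$-branches, each tuple an initial segment of the next, so that $\vec b_k$ is positive over $N$ and carried by $p_k$. Let $p_0 = p$ and $\vec b_0 = \vec b$.

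Given $p_k$ and $\vec b_k$, use Lemma \ref{dense} to find $p_{k+1} \le p_k$ in $D_k \cap N$ which carries $\vec b_k$. Write $\alpha = \alpha_{p_{k+1}}$. If $P^k \notin \Gamma_{p_{k+1}}$, let $\vec b_{k+1} = \vec b_k$. Otherwise, choose $\vec x \in P^k$ of height $\alpha$ which is carried by $p_{k+1}$ and disjoint from $\vec b_k \res \alpha$. The tree $P^k[\vec x]$ is positive and lies in $N$, so it has a witness $(W,\pi_0,\ldots,\pi_{m-1}) \in N$. By Proposition \ref{amalgamation}, we can choose $j < m$ so that
$$
\vec b_{k+1} = \vec b_k \cat \pi_j(s_k(W))
$$
is positive over $N$. Its restriction to $\alpha$ is $(\vec b_k \res \alpha) \cat \vec x$, so $p_{k+1}$ carries it.

The resulting sequence is generic for $N$, and every entry of every $\vec b_k$ survives. Let $s \in \Scal$ and $P \in \bigcup_k \Gamma_{p_k}$. At infinitely many stages we appended a tuple $\pi(s(W))$ with $\pi : W \to P$ in $N$. These tuples are injective and pairwise disjoint, since every $\vec b_k$ is injective. So the sequence obeys $s$.
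\end{proof}

\begin{thm} \label{totally proper}
The forcing $\p$ is totally proper and adds an uncountable clique.
\end{thm}

\begin{proof}
For total properness, apply Proposition \ref{sequences} to a single true selector and then use Lemma \ref{true bound}. If $G$ is a generic filter, then $\bigcup_{p \in G} B_p$ is a clique. It is uncountable by Lemma \ref{generic clique} and the preservation of $\omega_1$.
\end{proof}

This completes the proof of Theorem \ref{main forcing}.

\section{Weak Properness} \label{weak}

When Proposition \ref{amalgamation} is applied over many models at once, the index $j$ may depend on the model. We handle this by discarding models. Recall that if a well-ordered set of type $\omega^\xi$ is covered by finitely many subsets, then one of them has type $\omega^\xi$.

A \emph{chain of models} is a countable set $\Ncal$ of suitable models, linearly ordered by $\in$, such that $\Ncal \cap N \in N$ for all $N \in \Ncal$. Let $\delta_\Ncal = \sup \{ \delta_N : N \in \Ncal \}$.

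\begin{prop} \label{chains}
Assume the following:
\begin{enumerate}
\item $\Ncal$ is a chain of models of order type $\omega^\xi$, where $\xi < \omega_1$;
\item $p \in \p$ belongs to every member of $\Ncal$;
\item $\vec b$ is a tuple of height $\delta_\Ncal$ which is carried by $p$ and positive over every member of $\Ncal$.
\end{enumerate}
Then there is $q \le p$ with $\alpha_q = \delta_\Ncal$ which carries $\vec b$ and is a total master condition for each model in a subset of $\Ncal$ of order type $\omega^\xi$.
\end{prop}

\begin{proof}
We use induction on $\xi$. If $\xi = 0$, there is only one model, and we apply Proposition \ref{sequences} and Lemma \ref{true bound}.

Suppose that $\xi > 0$ and let $\delta = \delta_\Ncal$. Fix ordinals $\xi_k < \xi$ with $\sum_{k<\omega} \omega^{\xi_k} = \omega^\xi$. List the promises in $\bigcup \Ncal$ as $\langle P^k : k < \omega \rangle$, repeating each infinitely often. We construct a descending sequence of conditions $p_k$ and tuples $\vec b_k$ of height $\delta$, each tuple an initial segment of the next, so that $p_k$ carries $\vec b_k$ and the set
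$$
\Ncal_k = \{ N \in \Ncal : p_k \in N \text{ and } \vec b_k \text{ is positive over } N \}
$$
has order type $\omega^\xi$. Start with $p_0 = p$ and $\vec b_0 = \vec b$.

Suppose that $p_k$ and $\vec b_k$ are given. For any $N \in \Ncal$, the set $\Ncal_k \cap N$ is definable from $T$, $H$, $\Ccal$, $\Ncal \cap N$, $p_k$, and $\vec b_k \res \delta_{\Ncal \cap N}$. If $N \in \Ncal_k$, all of these parameters are in $N$. So $\Ncal_k$ is a chain of models.

Let $\Mcal_k$ be the initial segment of $\Ncal_k$ of type $\omega^{\xi_k}$, let $N$ be the next member of $\Ncal_k$, and let $\gamma = \delta_{\Mcal_k}$. Apply the inductive hypothesis to $\Mcal_k$, $p_k$, and $\vec b_k \res \gamma$. This gives $p_{k+1} \le p_k$ with $\alpha_{p_{k+1}} = \gamma$ which carries $\vec b_k$ and is a total master condition for each member of a set $\Mcal_k' \subseteq \Mcal_k$ of type $\omega^{\xi_k}$. Since $\Mcal_k$, $p_k$, and $\vec b_k \res \gamma$ are in $N$, we can take $p_{k+1} \in N$.

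If $P^k \notin \Gamma_{p_{k+1}}$, let $\vec b_{k+1} = \vec b_k$. Then $\Ncal_{k+1}$ contains a non-empty final segment of $\Ncal_k$ and so has type $\omega^\xi$. Otherwise, choose $\vec x \in P^k$ of height $\gamma$ which is carried by $p_{k+1}$ and disjoint from $\vec b_k \res \gamma$. Fix a witness $(W,\pi_0,\ldots,\pi_{m-1}) \in N$ for $P^k[\vec x]$ and a node $w \in W_\delta$. For each $N' \in \Ncal_k$ with $N \subseteq N'$, Proposition \ref{amalgamation} gives some $j < m$ such that $\vec b_k \cat \pi_j(w)$ is positive over $N'$. These models form a set of type $\omega^\xi$, so a single $j$ works on a subset of type $\omega^\xi$. Let $\vec b_{k+1} = \vec b_k \cat \pi_j(w)$ for this $j$. Then $p_{k+1}$ carries $\vec b_{k+1}$, and $\Ncal_{k+1}$ has type $\omega^\xi$.

This finishes the construction. Each model in $\Mcal_{k+1}$ contains $p_{k+1}$, hence $\delta_{\Mcal_k}$, and so comes after every model in $\Mcal_k$. Therefore $\bigcup_k \Mcal_k'$ has type $\omega^\xi$. In particular it is cofinal in $\Ncal$, so the ordinals $\alpha_{p_k}$ are cofinal in $\delta$. Every entry of every $\vec b_k$ survives. For each $P \in \bigcup_k \Gamma_{p_k}$ we appended infinitely many members of $P_\delta$, and these are injective and pairwise disjoint. So Lemma \ref{limits} gives a lower bound $q$ with $\alpha_q = \delta$ which carries $\vec b$. It is a total master condition for every member of $\bigcup_k \Mcal_k'$.
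\end{proof}

\begin{thm} \label{weakly proper}
The forcing $\p$ is weakly $(<\!\omega_1)$-proper.
\end{thm}

\begin{proof}
Let $\langle N_i : i \le \alpha \rangle$ be a tower of suitable models and let $p \in \p \cap N_0$. By Theorem \ref{totally proper}, we may assume that $\alpha > 0$ and fix a total master condition $q_0 \le p$ for $N_0$ with $q_0 \in N_1$. Write $\alpha = \omega^{\xi_0} + \cdots + \omega^{\xi_{l-1}}$, with partial sums $0 = \beta_0 < \cdots < \beta_l = \alpha$.

Suppose that $m < l$ and $q_m \in N_{\beta_m+1}$ is given. The set $\{ N_{i+1} : \beta_m \le i < \beta_{m+1} \}$ is a chain of models of type $\omega^{\xi_m}$. By Lemma \ref{starting tuple} and Proposition \ref{chains}, some $q_{m+1} \le q_m$ is a total master condition for each model in a subset of this chain of the same type. If $m+1 < l$, we can take $q_{m+1} \in N_{\beta_{m+1}+1}$ by elementarity. Note that $q_{m+1}$ is a total master condition for $N_{\beta_{m+1}}$. This is immediate if $\xi_m = 0$, and otherwise it follows from the continuity of the tower.

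Let $I$ be the set of $i \le \alpha$ such that $q_l$ is a total master condition for $N_i$. Then $0 \in I$, and $I$ meets each interval $(\beta_m,\beta_{m+1}]$ in a set with the same order type as that interval. So $I$ has type $\alpha+1$.
\end{proof}

\section{The Iteration} \label{iteration}

The two remaining properties follow from Proposition \ref{sequences}, used with more than one selector.

\begin{lemma} \label{complete}
Suppose that $\R$ is totally proper and forces that $\dot \Q$ is either trivial or of the form $\p(T,H,\Ccal)$. Then $\dot \Q$ satisfies the iteration condition for $\R$.
\end{lemma}

\begin{proof}
Let $N_0$, $N_1$, $\bar G$, $G_0,\ldots,G_{k-1}$, and $\dot q$ be as in Definition \ref{iteration condition}. Some member of $\bar G$ decides whether $\dot \Q$ is trivial, and we may assume that it is forced not to be. Fix names in $N_0$ for a triple which defines $\dot \Q$.

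Suppose that $G \supseteq \bar G$ is generic over $V$. Then $N_0[G]$ is suitable in $V[G]$. A statement about the values of names from $N_0$ holds in $N_0[G]$ iff some member of $\bar G$ forces it to hold in $H(\lambda)$. Hence the transitive collapse $M$ of $N_0[G]$ does not depend on $G$, and neither does the map which sends a name in $N_0$ to the collapse of its value. Both are definable in $V$ from $N_0$, $\R$, and $\bar G$, so both belong to $N_1$.

Under the collapse, selectors for $N_0[G]$ correspond to \emph{selectors for $M$}, by which we mean functions assigning a cofinal branch to each $\omega_1$-tree of $M$. Selectors for $M$ and $\omega$-sequences from $M$ are hereditarily countable, so they all lie in $V$. Moreover, whether a sequence is generic and obeys a given selector can be read off from $M$ and the collapsed objects, in a way which is absolute between $V$ and its generic extensions.

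Let $E$ be the set of $t \in \R$ which force that $\bar G \subseteq \dot G$ and for which there is a selector $s_t \in V$ for $M$ such that $t$ forces that $s_t$ is the collapse of a true selector for $N_0[\dot G]$. Then $E \in N_1$. By the previous paragraph, $E$ is dense below any condition forcing $\bar G \subseteq \dot G$. Any other condition has an extension which is incompatible with some member of $\bar G$. Since $G_l$ is $N_1$-generic and contains $\bar G$, we can therefore pick $t_l \in G_l \cap E$ for each $l < k$.

Work in an extension $V[G]$ with $t_0 \in G$. Apply Proposition \ref{sequences} to $N_0[G]$, the condition $\dot q^G$, and the selectors which collapse to $s_{t_0},\ldots,s_{t_{k-1}}$. The collapse of the resulting sequence lies in $V$. So in $V$ we can choose names $\dot q_n \in N_0$ for its terms, with $\dot q_0 = \dot q$. By absoluteness, each $t_l$ forces that $\langle \dot q_n : n < \omega \rangle$ is a generic sequence for $N_0[\dot G]$ which obeys a true selector. By Lemma \ref{true bound}, each $t_l$ forces that it has a lower bound. Since $N_0$ and $t_0,\ldots,t_{k-1}$ are in $N_1$, there is such a sequence of names in $N_1$.
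\end{proof}

\begin{lemma} \label{pic}
Every forcing of the form $\p = \p(T,H,\Ccal)$ has the $\omega_2$-p.i.c.
\end{lemma}

\begin{proof}
Let $N$, $N'$, $h$, and $p$ be as in $(*)$. Using the $\lhd$-least triple which defines $\p$, we may assume that both models are suitable. They have the same intersection $\delta$ with $\omega_1$, and $h$ fixes $T \res \delta$ pointwise. Hence $h(r) = (\alpha_r,A_r,B_r,h[\Gamma_r])$ for all $r \in \p \cap N$.

Let $s$ be a true selector for $N$. For each $\omega_1$-tree $W \in N$, choose a node $w_W$ of height $\delta$ in $h(W)$, and let
$$
s'(W) = \{ h^{-1}(w_W \res \gamma) : \gamma < \delta \}.
$$
Then $s'$ is a selector for $N$. If $P$ is a promise and $\pi : W \to P$ is a morphism, both in $N$, then $\pi(s'(W))$ is the branch below $h(\pi)(w_W)$, which is a member of $h(P)_\delta$.

By Proposition \ref{sequences}, fix a generic sequence $\langle p_k : k < \omega \rangle$ for $N$ which starts with $p$ and obeys both $s$ and $s'$. For every $P \in \bigcup_k \Gamma_{p_k}$, the set of surviving nodes of $T_\delta$ fulfills both $P$ and $h(P)$. Apply Lemma \ref{limits} with $\Gamma = \bigcup_k (\Gamma_{p_k} \cup h[\Gamma_{p_k}])$. The resulting condition $q$ lies below every $p_k$ and every $h(p_k)$. So $q$ is a total master condition for both models. It forces that $\dot G \cap N$ is generated by the conditions $p_k$ and that $\dot G \cap N'$ is generated by their images, which proves $(*)$.
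\end{proof}

\begin{proof}[Proof of Theorem \ref{main CH}]
Start with a model of $2^\omega = \omega_1$ and $2^{\omega_1} = \omega_2$. By an \emph{instance} we mean an $\omega_1$-tree with underlying set $\omega_1$ together with finitely many open graphs on it whose union is rich. Define a countable support iteration $\langle \R_\xi, \dot \Q_\xi : \xi < \omega_2 \rangle$. At stage $\xi$ a bookkeeping function provides a name. If it names an instance, then $\dot \Q_\xi$ is a poset $\p(T,H,\Ccal)$ for that instance. Otherwise $\dot \Q_\xi$ is trivial.

By Theorems \ref{totally proper} and \ref{weakly proper} and Lemma \ref{complete}, Theorem \ref{EN theorem} applies. So $\R_{\omega_2}$ is totally proper, and it preserves $\omega_1$ and \CH. By Lemma \ref{pic} and Theorem \ref{pic theorem}, it is $\omega_2$-c.c. Since the iterands have size at most $2^{\omega_1}$, the usual count of names shows that $2^{\omega_1} = \omega_2$ at every stage and that every subset of $\omega_1$ in the final model appears at an earlier stage. We can thus arrange that every instance in the final model is considered at some stage $\xi < \omega_2$.

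Such an instance is already an instance at stage $\xi$, because a subtree in the intermediate model remains a subtree in the final model and so contains the required pair. Hence $\dot \Q_\xi$ adds an uncountable clique for one of its graphs, and this clique stays uncountable. So the final model satisfies $\CH + \ORT$, and Lemma \ref{consequences} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main basis}]
We quote two facts. First, $\MA$ implies that the Countryman line $C = C(\rho_0)$ embeds into each of its uncountable suborders (\cite[Th.\ 2.1.12]{To07}).\footnote{We do not use \cite[Cor.\ 2.1.13]{To07}, which is corrected in \cite{MT}.} Second, under \CH\ any two $\aleph_1$-dense sets of reals can be made isomorphic by a c.c.c.\ forcing of size $\omega_1$ (\cite{Ba73}). Let \textsf{BA} be the statement that all $\aleph_1$-dense sets of reals are isomorphic. It implies that any set $X$ of $\aleph_1$ reals embeds into every uncountable set of reals.

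Assume \ORT, $\MA$, and \textsf{BA}. By Lemma \ref{consequences}, every Aronszajn line is compatible with $C$, so by the first fact it embeds $C$ or $C^*$. Every other uncountable linear order embeds $\omega_1$, $\omega_1^*$, or $X$. So these five orders form a basis, and it suffices to obtain the three assumptions.

The Bounded Proper Forcing Axiom implies $\MA$. It also implies that any $\Sigma_1$ statement with parameters in $H(\omega_2)$ which is forced by a proper forcing is true (\cite{Bag}). The existence of an uncountable clique in a given graph on $\omega_1$ is such a statement, so \ORT\ follows from Theorem \ref{main forcing}. We get \textsf{BA} in the same way, by first forcing \CH\ with countable conditions and then using the second fact.

For consistency relative to \ZFC, repeat the iteration in the proof of Theorem \ref{main CH}, letting the bookkeeping also list all c.c.c.\ posets on $\omega_1$ and all pairs of $\aleph_1$-dense sets of reals. For a poset we force with it, and for a pair we use the forcing from the second fact. Every iterand is proper and has the $\omega_2$-p.i.c. So the iteration is proper, and by Theorem \ref{pic theorem} it is $\omega_2$-c.c.\ and \CH\ holds at every stage before $\omega_2$, as the second fact requires. Being an instance, being c.c.c., and being $\aleph_1$-dense all pass down from the final model to the intermediate models containing the object. Hence the final model satisfies \ORT, $\MA$, and \textsf{BA}.
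\end{proof}

\section{Further Results and Open Problems} \label{further}

In the model of Theorem \ref{main CH}, for any Countryman line $C$, the uncountable suborders of $C$ and $C^*$ form a basis for the Aronszajn lines. For $C = C(\rho_3)$ this is the scenario proposed in \cite{KM}. The basis cannot be made finite. Call an uncountable linear order \emph{minimal} if it embeds into each of its uncountable suborders.

\begin{prop}
Assume $\CH + \ORT$. Then no Aronszajn line is minimal, and the Aronszajn lines have no finite basis.
\end{prop}

\begin{proof}
If $L$ were a minimal Aronszajn line, then by (C), $\{ L, L^* \}$ would be a basis for the Aronszajn lines. This contradicts \CH\ by \cite[Cor.\ 4.11(a)]{Ba82}. In a finite basis, some member has no other member strictly below it under embeddability, and that member is a minimal line.
\end{proof}

The consistency of there being no minimal Aronszajn line is due to Moore \cite{Mo07}, who used a uniformization principle instead.

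Our model has no Suslin trees, and we have not obtained a version of Theorem \ref{main CH} which preserves one. So the fifth problem of \cite{KM} is not settled here.

\begin{problem}[Krueger and Martinez Mendoza]
Can \CH\ hold and a Suslin tree exist while the Aronszajn lines without Suslin suborders are pairwise compatible?
\end{problem}

By induction, statement (1) of Theorem \ref{main CH} extends to any finite number of lines.

\begin{problem}
Is \CH\ consistent with the same statement for countably many Aronszajn lines at once?
\end{problem}

Finally, our posets may have size $2^{\omega_1}$.

\begin{problem}
Does the forcing axiom for proper posets of size $\omega_1$ imply \ORT?
\end{problem}

\end{document}
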